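# THE SIZE OF SELF-REPELLING FRACTIONAL BROWNIAN MOTION AT AND BELOW THE CRITICAL DIMENSION

Claude

*Autonomous unpublished manuscript*

Consider a $d$-dimensional fractional Brownian motion with Hurst parameter $H$, penalized on $[0,T]$ by its approximated self-intersection local time. For $Hd<2$ this polymer has been conjectured to have size $T^{(2H+2)/(d+2)}$. We prove that for $d\ge5$, weak repulsion and $H$ in an interval $[H_0,2/d]$, the size is of exact order $T^H$ and the rescaled paths are tight. If $Hd=2$, they converge to fractional Brownian motion, with no logarithmic correction. If $Hd<2$, no limit point is Gaussian.

**1. Introduction.** Let $B$ be a fractional Brownian motion in $\mathbb R^d$, so that its coordinates are independent and have increments of variance $|t-s|^{2H}$. With $p_\varepsilon$ the heat kernel, its approximated self-intersection local time is
$$I_\varepsilon=\int_0^T\!\!\int_0^t p_\varepsilon(B_t-B_s)\,ds\,dt .$$
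Extending work of Varadhan (1969), Hu and Nualart (2005) showed that for $d\geq 2$ the variable $I_\varepsilon-\mathbb EI_\varepsilon$ has an $L^2$ limit exactly when $Hd<3/2$. Such renormalizations are motivated by the polymer model of Edwards (1965), in which a path receives the weight $e^{-\beta I_\varepsilon}$. Grothaus, Oliveira, da Silva and Streit (2011) constructed the fractional model for $Hd\le1$.

The central question about a polymer is how its size grows with $T$. The free path has double points exactly when $Hd<2$ [see Talagrand (1998)]. In that range Bornales, Oliveira and Streit (2011) predicted the size $T^{\nu_F}$, with the Flory exponent
$$\nu_F=\frac{2H+2}{d+2}>H. \tag{1}$$
Chen, Kuzgun, Mueller and Xia (2023) proved this for the radius of gyration when $d=1$. For $H<1/2$ and $Hd>1$ their bounds place the radius between $T^{1/d}$ and $T^{H+1/2}$.

We determine the exponent on the critical line $Hd=2$ and in an interval below it. For $D\subset D_T=\{(s,t):0\le s<t\le T\}$ and $g>0$, let $W(D)$ be either the *soft* weight
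$$\exp\Big(-\iint_DV(B_t-B_s)\,ds\,dt\Big),\qquad V\text{ even},\quad 0\le V(x)\le g(1+|x|)^{-d-1},$$
or the *hard* weight
$$\mathbf 1\{|B_t-B_s|>g\text{ for all }(s,t)\in D\text{ with }t-s\ge1\}.$$
Let $\mathbb Q_T$ be the probability measure proportional to $W(D_T)\,d\mathbb P$. Let $\mu_T$ be the law under $\mathbb Q_T$ of $X_t=T^{-H}B_{Tt}$, $0\le t\le1$. The radius of gyration $R_T$ is defined by $R_T^2=\min_x T^{-1}\int_0^T|B_t-x|^2dt$.

THEOREM 1. *Let $d\ge5$. There are $H_0<2/d$ and $g_0,c,C>0$, depending only on $d$, such that for $H_0\le H\le2/d$, $g\le g_0$, $T\ge1$ and $\lambda>0$:*

(i) $\displaystyle\mu_T\Big(\sup_{s\ne t}\frac{|X_t-X_s|}{|t-s|^H\sqrt{\log(2/|t-s|)}}>\lambda\Big)\le Ce^{-c\lambda^2}$;

(ii) $\mathbb Q_T\big(\min(|B_T|,R_T)\le\lambda T^H\big)\le C\lambda^c$.

*In particular, the laws $\mu_T$ are tight, and the means of $|B_T|^2$ and $R_T^2$ lie between $cT^{2H}$ and $CT^{2H}$.*

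THEOREM 2. *Let $d\ge5$, $g\le g_0$ and $H=2/d$. As $T\to\infty$, $\mu_T$ converges weakly to the law of fractional Brownian motion, and $\int|B_T|^2d\mathbb Q_T\sim dT^{2H}$. The same holds if $H\uparrow2/d$ and $T\to\infty$ jointly, at any rates.*

THEOREM 3. *Let $d\ge5$, $g\le g_0$ and $H_0\le H<2/d$. In the soft case suppose that $V$ is bounded away from zero near the origin. Then every limit point $\mu$ of $\mu_T$, as $T\to\infty$, is non-Gaussian and satisfies*
$$\lim_{r\downarrow0}r^{1/H}\log\mu(\|X\|_\infty<r)=-\infty .$$

So (1) is false in every dimension $d\ge5$, in particular for the model of Chen, Kuzgun, Mueller and Xia at small coupling. Just below the critical line, repulsion changes the scaling limit but leaves the exponent equal to $H$.

By scaling, the weight $e^{-\beta I_\varepsilon}$ is the soft weight with $V=\beta\varepsilon^{1/H-d/2}p_1$ and length $T\varepsilon^{-1/(2H)}$. For $H_0\le H<2/d$, Theorem 1 therefore applies to *every* $\beta>0$ once $\varepsilon$ is small, with constants independent of $\beta$. For $H=2/d$ and small $\beta$, Theorem 2 says that the interaction disappears as $\varepsilon\to0$.

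We do not prove that the limit point in Theorem 3 is unique. Our $H_0$ is very close to $2/d$, and the method does not cover $d\le4$.

That a nonlocal elastic energy is not renormalized is a familiar principle of perturbative physics; see Fisher, Ma and Nickel (1972). The perturbation theory of self-avoiding manifolds is developed in David, Duplantier and Guitter (1994). The closest rigorous results below a critical dimension are those of Mitter and Scoppola (2000), for a fractional chain interacting with a fixed impurity, and Slade (2018), for the susceptibility of a long-range walk. The first interaction is local in time, and the second model has a representation as a local field theory. Neither property is available here.

We take finite-range decompositions and large-field regulators from the renormalization group literature [Brydges and Yau (1990), Mitter and Scoppola (2000)], but follow no coupling constant. We show that the model stays close to the Gaussian one as long as self-intersections are unlikely at each scale. They are unlikely because the sum of two path segments has small volume, which in turn comes from the identity $x+y=y+x$. The covering used there is in the spirit of Talagrand (1998).

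Section 2 sets up the renormalization, Section 3 derives three estimates from it, and Section 4 closes the induction. The theorems are proved in Sections 5 and 6. Section 7 contains two lemmas that are independent of the induction.

**2. Renormalization over time scales.** Throughout, $d\ge5$ and $2/(d+\frac12)\le H\le2/d$, so $H\le2/5$. Put $\epsilon=2-Hd$. We fix, in this order, a small $\kappa>0$, a large power of two $L$, and a small $\eta_0>0$. Constants $c,C$ depend only on $d$. Constants $C_L$ may also depend on $\kappa,L$, and $c_*,C_*$ on $\kappa,L,\eta_0$.

*The noise.* Let $\chi\ne0$ be an even function of Gevrey class $3/2$, supported in $[-1/100,1/100]$, with Fourier transform $\mathcal F\chi\ge0$. Define $\psi$ by $\mathcal F\psi=\mathcal F\chi*e^{-\sqrt{|\cdot|}}$. Then $\psi$ is supported in the same interval, and $\mathcal F\psi(p)\asymp e^{-\sqrt{|p|}}$ by subadditivity of the square root. For an $\mathbb R^d$-valued white noise $\mathcal N$ on $\mathbb R\times(0,\infty)$, set
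$$\zeta^{y_0,y_1}_t=c_H\int_{y_0}^{y_1}\!\!\int_{\mathbb R}y^{H-1}\psi\Big(\frac{t-u}{y}\Big)\mathcal N(du,dy).$$
When $y_1=\infty$ only increments are defined. By scaling, for a suitable $c_H$ the increments of $\zeta^{0,\infty}$ are those of $B$. A random variable is *supported on* $J\subset\mathbb R$ if it depends only on the noise in $\{\operatorname{dist}(u,J)\le y/100\}$. This is true of $B_t-B_s$ for $s,t\in J$.

With $A_0$ the constant of Lemma 12, put
$$[h]_{\ell,x}=\sup_{m\ge1}\ \sup_{|t-x|\le10\ell}\frac{\ell^{m-H}|h^{(m)}(t)|}{A_0^m(m!)^2}.$$
For $\Lambda\ge1$,
$$[h]_{\ell,x}\le\Lambda^{H-1}[h]_{\Lambda\ell,x'}\quad\text{if }|x-x'|\le10(\Lambda-1)\ell. \tag{2}$$

*Levels.* Choose $K$ with $L^{K-1}<T\le L^K$, and let $\ell_k=TL^{k-K}$ for integers $k\le K+1$. Level $k$ has *nodes* $i\ell_k$ and *cells* $[i\ell_k,(i+1)\ell_k]$, both indexed by $i$. The noise with $y\le\ell_k$ is *fine*, and $E_k$ integrates it out. The fine noise with $|u-i\ell_k|\le\ell_k/50$ is the *state* $i$. The fine noise between states $i$ and $i+1$ is the *interior* of cell $i$. The *background* is $\varphi_k=\zeta^{\ell_k,\infty}$, and
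$$G_i=\exp\big(\kappa+\kappa[\varphi_k]_{\ell_k,i\ell_k}^2\big).$$

For $k\ge0$, the weight $w_i$ will be a positive constant times
$$W\big(\{(s,t)\in D_T:\ i\ell_k\le s<(i+1)\ell_k,\ t-s\le\ell_k/100\}\big).$$
Of the fine noise, it involves only the states $i,i+1$ and the interior $i$. Let $\bar w_i$ be its average over that interior. We shall construct a decomposition
$$\bar w_i=a_ib_i+r_i,\qquad a_i,b_i\ge0,$$
where $a_i$ involves only the state $i$, and $b_i$ only the state $i+1$. All these functions are bounded. They depend on the background only through its increments on the cells $i-1,i,i+1$, and are even under a simultaneous sign change of noise and background. For $k<0$ we put $w_i=a_i=b_i=1$.

Write $c_i=E_k[b_{i-1}a_i]$. We say that $\mathcal H_k(\eta)$ holds if, for every deterministic smooth background with finite seminorms,
$$|c_i-1|\le\eta G_i, \tag{3}$$
$$E_k\big[b_{i-1}|r_i\cdots r_{j-1}|a_j\big]\le\eta^{j-i}G_i\cdots G_j\qquad(i<j). \tag{4}$$
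For $\eta\le\eta_0$, (3) implies $c_i\le G_i$.

To *expand* a factor $w_i$ under an expectation is to replace it by $a_ib_i+r_i$, or by $a_ib_i+|r_i|$ in upper bounds. This is allowed when no other factor involves the interior $i$. The states are independent. So each term in the full expansion of $E_k[b_{p-1}w_p\cdots w_{q-1}a_q]$ is a product of *links* $E_k[b_{i-1}r_i\cdots r_{j-1}a_j]$, $i\le j$, and each node lies in one link. We may further write $c_i=1+(c_i-1)$. The *order* of a term is its number of factors $r_i$ and $c_i-1$. A term of order $m$ is bounded by $\eta^mG_p\cdots G_q$. The terms of order one are
$$c_i-1\quad\text{and}\quad E_k[b_{i-1}r_ia_{i+1}]. \tag{5}$$

*The next level.* Use units in which $\ell_k=1$. Cells and nodes of level $k+1$ are called *big*, and their functions carry hats. We have $\varphi_k=\zeta+\hat\varphi$ with $\zeta=\zeta^{1,L}$, whose noise we call *new*. Consider a big cell, with cells numbered $0,\dots,L-1$, and let $\hat E$ integrate over its interior. Put $p=L/4$, $q=3L/4$ and
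$$P_-=w_0\cdots w_{p-1}a_p,\qquad P_+=b_{q-1}w_q\cdots w_{L-1},$$
$$\Sigma=\sum_{p<i<q}(c_i-1)+\sum_{p\le i<q}E_k[b_{i-1}r_ia_{i+1}].$$
Let $E^\circ$ integrate over the new noise in the strip $|u-L/2|\le L/50$. Split $E^\circ\Sigma=\Sigma_-+\Sigma_+$ according to whether $i<L/2$ or $i\ge L/2$. Then $(P_-,\Sigma_-)$ involves only noise to the left of the strip, and $(P_+,\Sigma_+)$ only noise to its right. Define provisionally
$$\hat a=\hat E\big[P_-|1+\Sigma_-|\big],\quad \hat b=\hat E\big[P_+|1+\Sigma_+|\big],\quad \hat w=w_0\cdots w_{L-1}(1-\Delta). \tag{6}$$
Here $1-\Delta=W(D)$, where $D$ consists of the pairs $(s,t)$ that belong to the big cell and were absent at level $k$.

Finally, let $z_I$ be the value of $E_{k+1}[\hat b_{I-1}\hat a_I]$ at $\hat\varphi=0$, and divide $\hat w_I$ and $\hat a_I$ by $z_I$. The locality and symmetry properties are preserved. By induction, $w=a=b=1$ on cells at distance at least $2\ell_k$ from $[0,T]$. Also, the functions attached to the cells in $[0,T]$, except the first two and the last, are translates of one another.

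*Chain measures.* A *chain measure* of level $k$ is a measure $\nu$ with $\mathbb P$-density
$$b_{i-1}\xi_i\cdots\xi_{j-1}a_j,\qquad \xi_l\in\{w_l,|r_l|\},\quad j-i\le3L.$$
Its *body* is the union of the cells carrying $w$. Under $\mathcal H_k(\eta_0)$ its mass is at most $C_L$, by Lemma 12(i). The variable $\Delta_I$ is supported on the block $M_I=[IL,(I+1)L+\lceil L/100\rceil]$. Define
$$\gamma_k=\sup\{\nu(\Delta_I):\ I\in\mathbb Z,\ \nu\text{ of level }k\text{ with body containing }M_I\}.$$

PROPOSITION 4. *For each $\eta\in(0,\eta_0]$ there is $\gamma(\eta)>0$ such that $\mathcal H_k(\eta)$ and $\gamma_k\le\gamma(\eta)$ imply $|z_I-1|\le C_L\eta\le1/2$ and $\mathcal H_{k+1}(\eta/2)$.*

PROOF. We write $E_\zeta$ and $\|\cdot\|_p$ for the expectation and norms in the new noise, with $\hat\varphi$ fixed.

*Step* 1. Let $\mathcal A$ be a finite set of nodes, each within distance $2L$ of a set $\hat{\mathcal A}$ of big nodes. By (2) and Lemma 12(i),
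$$\Big\|\prod_{i\in\mathcal A}G_i\Big\|_{100}\le e^{C\kappa|\mathcal A|}\prod_{I\in\hat{\mathcal A}}\hat G_I^{1/100}, \tag{7}$$
because $10L^{2H-1}\le1/100$. Let $\Pi_I$ be the product of the $G_i$ over the nodes in the big cell $I$, and let $\Gamma_I=\Pi_I^2(E^\circ\Pi_I)^3$. Then $\|\Gamma_I\|_{20}\le C_L\hat G^{1/20}$, where $\hat G$ may be taken at either endpoint. The $\Gamma_I$ with indices of the same parity are independent, so
$$\Big\|\prod_I\Gamma_I\Big\|_8\le\prod_I\|\Gamma_I\|_{20}. \tag{8}$$

*Step* 2. We prove (3) at level $k+1$. We have $|\Sigma_\pm|\le C_L\eta E^\circ\Pi_I$ and $\big||1+x|-1-x\big|\le x^2$. Expanding (6) therefore gives, before normalization,
$$\hat c_I=1+\sum_UE_\zeta U+O(C_L\eta^2\hat G_I),$$
with at most $3L$ terms $U$ of the form (5). Each $U$ is an even function of the increments of the background on an interval of length at most five. At $\hat\varphi=0$ it satisfies $\|U\|_2\le C\eta$. Thus $|z_I-1|\le C_L\eta$, and Lemma 12(ii) gives
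$$|\hat c_I-z_I|\le\big(C\kappa^{-1}L^{2H-1}\eta+C_L\eta^2\big)\hat G_I\le\tfrac14\eta\hat G_I .$$
Now divide by $z_I\ge1/2$.

*Step* 3. Consider the link containing $\Delta_I$, the factors $w_i$ of $M_I$, and between zero and three factors $|r|$ on each side. Let $\delta_I$ be the sum of these sixteen links. Then $\mathbb E\delta_I\le16\gamma_k$, and $\|\delta_I\|_8\le C_L\hat G_I^{1/100}$ by (7). We claim that, if $\gamma(\eta)$ is small enough,
$$\|\delta_I\|_4\le\eta^4\hat G_I^{1/4}\quad\text{for every }\hat\varphi. \tag{9}$$
The $L^8$ bound proves this when $[\hat\varphi]_{L,IL}$ exceeds some $S(\eta)$. By Markov's inequality there is one background, with seminorm at most $C$, at which $\|\delta_I\|_1\le C\gamma_k$. By interpolation, $\|\delta_I\|_2$ is small there. Now $\delta_I$ is a function of the increments of $\zeta+\hat\varphi$ on an interval of length $2L$. So Lemma 12(ii) and the Cauchy–Schwarz inequality show that $\|\delta_I\|_1\to0$ as $\gamma_k\to0$, uniformly over backgrounds with seminorm at most $S(\eta)$. A second interpolation gives (9).

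*Step* 4. In one big cell, expand the factors $w_i$, $p-1\le i\le q$, in both $w_0\cdots w_{L-1}$ and $P_-P_+(1+\Sigma)$, and integrate over the states $p,\dots,q$. By the choice of $\Sigma$, the terms of order zero and one agree. Moreover,
$$\hat E[P_-P_+(1+\Sigma)]=\hat E[P_-P_+(1+\Sigma_-+\Sigma_+)],\qquad \hat a\hat b=\hat E\big[P_-P_+|1+\Sigma_-||1+\Sigma_+|\big].$$
Counting $\Sigma_\pm$ as factors of order one, we obtain, before normalization,
$$|\hat r|\le\hat E[\mathcal R]+\hat E[w_0\cdots w_{L-1}\Delta]. \tag{10}$$
Here $\mathcal R$ is a sum of at most $C_L$ absolute values of terms of order at least two, in which the cells $i<p-1$ and $i>q$ still carry $w_i$.

Insert (6) and (10) in $E_{k+1}[\hat b_0|\hat r_1\cdots\hat r_n|\hat a_{n+1}]$. Consider a term in which $n_1$ big cells carry $\mathcal R$. Among the other $n-n_1$, keep a set $\mathcal B$ of at least half, all of the same parity, and bound the remaining $\Delta$'s by one. Expand all $w_i$ outside the blocks $M_I$, $I\in\mathcal B$.

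If at most three consecutive factors $r$ adjoin $M_I$ on each side, the link through $M_I$ is at most $\delta_I$. Otherwise bound $\Delta_I$ by one and expand $M_I$ too. Four adjoining factors then give $\eta^4$, and they are counted neither for another block nor in any $\mathcal R$. The $E_k$-expectation is therefore at most
$$C_L^{n+1}\eta^{2n_1}\prod_{I\in\mathcal B}(\delta_I+\eta^4)\prod_{I=0}^{n+1}\Gamma_I. \tag{11}$$
The $\delta_I$, $I\in\mathcal B$, are independent given $\hat\varphi$. By (8), (9) and Hölder's inequality, the $E_\zeta$-expectation of (11) is at most $C_L^{n+1}\eta^{2n}\hat G_1\cdots\hat G_{n+1}$. Summing and normalizing costs at most $4^{n+1}$. Since $\eta_0$ is small, this proves (4) with $\eta/2$. $\square$

Call level $k$ *regular* if $\mathcal H_j(\eta_0)$ holds for $j\le k$ and $\gamma_j\le\gamma(\eta_0)$ for $j<k$. Negative levels are regular. We next show how to estimate a chain measure at a finer level.

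For a finite union $J$ of cells of level $j$, let $|J|$ be its number of cells, $n(J)$ its number of components, and $G(J)$ the product of the $G_i$ over its nodes. For $F\ge0$ supported on $J$, define
$$\Phi_j^J(F)=\sum_{J'}\frac{\eta_0^{-(|J'|-|J|)/2}}{G(J')}E_j[F\,\omega(J,J')].$$
The sum is over finite unions of cells $J'\supset J$ all of whose components meet $J$. The weight $\omega(J,J')$ is the product of $w_i$ over the cells of $J$, of $|r_i|$ over the other cells of $J'$, and of $b_{p-1}a_q$ over the components $[p\ell_j,q\ell_j]$ of $J'$. At a regular level, expansion gives
$$\Phi_j^J(1)\le(1+\eta_0)^{|J|}(1-\sqrt{\eta_0})^{-2n(J)}\le e^{\kappa|J|}. \tag{12}$$

PROPOSITION 5. *Let $\nu$ be a chain measure of a regular level $k$, let $j\le k$, and put $N=3L^{k-j+1}$. Let $J$ be a nonempty union of cells of level $j$ in the body, with $n(J)\le n\le N$. If $0\le F\le1$ is supported on $J$, then*
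$$\nu(F)\le(eN/n)^{C_*n}e^{C\kappa|J|}\big(\mathbb E\,\Phi_j^J(F)\big)^{1/2}.$$

PROOF. Suppose $j<k$, and let $\hat J$ be the union of the parents of the cells of $J$. We claim that
$$\Phi_{j+1}^{\hat J}(F)\le C_*^{n(J)}e^{C\kappa|J|}\|\Phi_j^J(F)\|_2, \tag{13}$$
the norm being taken in the new noise.

Fix $\hat J'$ and put $m=|\hat J'|-|\hat J|$. On $\hat J$ use $\hat w\le2\prod w_i$. On the other cells repeat Step 4, without expanding the cells of $J$, and exclude from $\mathcal B$ the big cells adjacent to $\hat J$. At most $m+4n(J)$ of the big cells involved are not contained in $J$.

In each term, the links meeting $J$ combine into some $E_j[F\omega(J,J')]$, which is at most $\eta_0^{(|J'|-|J|)/2}G(J')\Phi_j^J(F)$. Every factor $r$ thus still gains $\sqrt{\eta_0}$, and (11) becomes
$$C_L^{m+n(J)}2^{|\hat J|}\,\eta_0^{n_1}\,\Phi_j^J(F)\prod_{I\in\mathcal B}(\delta_I+\eta_0^2)\;G(J)\prod_I\Gamma_I .$$
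Here $n_1+2|\mathcal B|\ge m-2n(J)$, and the last product is over the big cells involved that are not contained in $J$. Apply Hölder's inequality with exponents $2,4,8,8$, together with (7)–(9) and $|\hat J|\le|J|/L+2n(J)$. We get
$$E_{j+1}[F\omega(\hat J,\hat J')]\le C_*^{n(J)}e^{C\kappa|J|}(C_L\eta_0)^m\hat G(\hat J')\|\Phi_j^J(F)\|_2 .$$
Since $C_L\sqrt{\eta_0}\le1/2$, summing over $\hat J'$ proves (13).

Let $J_i$ be the union of the level $i$ ancestors of the cells of $J$. Expansion and the Cauchy–Schwarz inequality give $\nu(F)^2\le C_*\mathbb E[\Phi_k^{J_k}(F)^2]$. Now iterate (13) in $L^2(\mathbb P)$, using
$$\sum_in(J_i)\le\sum_i\min(n,NL^{j-i})\le Cn\log(eN/n),\qquad\sum_i|J_i|\le2|J|+4\sum_in(J_i),$$
and finish with (12). $\square$

**3. Estimates for chain measures.** In this section $\nu,k,j,N$ are as in Proposition 5, and all cells lie in the body. The *shape* of the path on a cell $Q=[x,x+\ell]$ is
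$$\sigma_Q(t)=\ell^{-H}(B_{x+\ell t}-B_x),\qquad0\le t\le1.$$
For $Q$ of level $j$, put
$$Y_Q=\ell_j^{-H}\sup_Q\big(\ell_j|\varphi_j'|+|\zeta^{\ell_j,\ell_{j+1}}|\big),\qquad Z_Q=\sum_{m\ge0}L^{-Hm}\max_{Q'}Y_{Q'},$$
where $Q'\subset Q$ has level $j-m$. Then $\|\sigma_Q\|_\infty\le2Z_Q$ and $\sup_Q|\zeta^{0,\ell_j}|\le\ell_j^HZ_Q$.

LEMMA 6. *For distinct cells $Q_1,\dots,Q_n$ of level $j$,*
$$\nu\Big(\sum_\alpha Z_{Q_\alpha}>\lambda n\Big)\le(eN/n)^{C_*n}e^{-c_*\lambda^2n}.$$
*Consequently,*
$$\nu\big(Z_Q>\lambda\sqrt{k-j+1}\text{ for some }j\le k\text{ and some }Q\text{ of level }j\big)\le C_*e^{-c_*\lambda^2}. \tag{14}$$

PROOF. We may assume $\lambda$ large. On the first event there are $m\ge0$ and cells $Q'_\alpha\subset Q_\alpha$ of level $j-m$ with $\sum Y_{Q'_\alpha}^2\ge c\lambda^2(m+1)^2n$. This last event does not involve the fine noise of level $j-m$. Its $\mathbb P$-probability is at most $C_*^ne^{-c_*\lambda^2(m+1)^2n}$, by Lemma 12(i) for the derivatives, and by Gaussian tails and finite dependence for the other part of $Y$. Apply Proposition 5 at level $j-m$ and (12), then sum over $m$ and the $L^{mn}$ choices. A union bound with $n=1$ gives (14). $\square$

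For $j<K$ and a Borel set $\mathcal S$ of shapes, define
$$\pi_j(\mathcal S)=\mathbb E\big[b_{i-1}w_ia_{i+1}\mathbf 1_{\mathcal S}(\sigma_i)/(G_iG_{i+1})\big].$$
Here $i$ is any cell of level $j$ in $[0,T]$ at distance at least $3\ell_j$ from the endpoints, and the choice does not matter. The measure $\pi_j$ is symmetric and dominated by the law of $\sigma_i$ under a chain measure. By (3), (4) and Lemma 12(i), its mass lies between $\mathbb E(G_iG_{i+1})^{-1}-3\eta_0\ge9/10$ and $1+\eta_0$.

LEMMA 7. *There is $\tau>0$ with the following property. If $\pi_j(\mathcal S)\ge1/3$ and $J\subset[0,T]$ is an interval of $M$ cells of level $j$, then*
$$\nu(\text{fewer than }\tau M\text{ cells of }J\text{ have shape in }\mathcal S)\le C_*^{k-j+1}e^{-cM}.$$

PROOF. Mark every third cell of $J$, staying three cells from its ends. With $f=1-\frac12\mathbf 1_{\mathcal S}$, the indicator $F$ of the event is at most $2^{\tau M}\prod f(\sigma_i)$, the product being over marked cells. Expand the unmarked cells. If both neighbors of a marked cell $i$ carry $ab$, its link is $u_iG_iG_{i+1}$, where
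$$u_i=E_j[b_{i-1}w_if(\sigma_i)a_{i+1}]/(G_iG_{i+1}).$$
Otherwise use $f\le1$ and expand $w_i$. This gives $\Phi_j^J(F)\le C2^{\tau M}\prod(u_i+3\eta_0)$.

The variables $(u_i+3\eta_0)/(1+4\eta_0)$ lie in $[0,1]$ and have mean at most $9/10$. By Lemma 12(iii), $\mathbb E\Phi_j^J(F)\le Ce^{-cM}$ when $\tau$ and $\eta_0$ are small. This $c$ does not depend on $\kappa$, so Proposition 5 with $n=1$ concludes the proof. $\square$

The next lemma says that displacements remain spread out when shapes are fixed.

LEMMA 8. *Let $J$ consist of at most $5n$ cells of level $j$, of which $n$ distinct ones $O_1,\dots,O_n$ are called gaps. Let $F$ be an event determined by the differences $B_t-B_s$ with $s,t$ in the other cells. For a path $x$ on those cells, $A\subset\{1,\dots,n\}$ and $z\in(\mathbb R^d)^A$, let $x^z$ be obtained by adding $\ell_j^Hz_\alpha$ to the right of $O_\alpha$ for each $\alpha\in A$. Suppose that $\{z:x^z\in F\}$ has Lebesgue measure at most $v^n$ for all $x$ and all $|A|\ge9n/10$. Then*
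$$\nu(F)\le\big((eN/n)^{C_*}v^{c_*}\big)^n.$$

PROOF. Work at level $j-m$, $m\geq 1$, in its units, and put $M=L^m$. In each gap choose $\lfloor M/30\rfloor$ disjoint groups of 30 consecutive cells. Expand all cells of the gaps in $\Phi_{j-m}^J(F)$. In a given term, call a gap *cut* if one of its groups contains no factor $r$. The terms with fewer than $9n/10$ cut gaps contribute at most $e^{CMn}\eta_0^{cMn}$.

Consider any other term, with set $A$ of cut gaps. Select a group $[i,i+30]$ without factors $r$ in each of them. Each inner node of such a group contributes a separate factor $c_l/G_l\le1$, which we discard. Apart from $F$, nothing that remains depends on the increments of the background on the intervals $[i+14,i+16]$.

Let $h_\alpha$ be the steps of Lemma 12(iv) on these intervals. Write the background as $\varphi^\perp+\sum_{\alpha\in A}\xi_\alpha h_\alpha$, with $\xi$ Gaussian and independent of $\varphi^\perp$. In each coordinate, the inverse covariance of $\xi$ is the Cameron–Martin Gram matrix of the $h_\alpha$. By Hadamard's inequality, $\xi$ has density at most $C^n$. Integrating $\mathbf 1_F$ over $\xi$ therefore gives at most $(CM^{Hd}v)^n$.

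Hence $\mathbb E\Phi_{j-m}^J(F)\le e^{CMn}(\eta_0^{cMn}+v^n)$. Since $\eta_0$ is small and $M^{C_*}\le C_*e^M$, Proposition 5 yields
$$\nu(F)\le\big[(eN/n)^{C_*}\big(e^{-M}+e^{CM}\sqrt v\big)\big]^n.$$
Take the largest $m\ge1$ with $e^{CM}\le v^{-1/4}$. If there is none, then $v\ge c_*$ and the claim is trivial. $\square$

**4. The probability of a self-intersection.** For shapes $f,f'$, let $\operatorname{vol}_\theta(f,f')$ be the Lebesgue measure of the $\theta$-neighborhood of $f([0,1])+f'([0,1])$.

LEMMA 9. *For all $v,\delta>0$ there are $\theta\in(0,1]$ and $\epsilon_1>0$ with the following property. If $\epsilon\le\epsilon_1$ and $k\le K$ is regular, there is a Borel set of shapes $\mathcal G_k=-\mathcal G_k$ such that:*

(i) *$\operatorname{vol}_\theta(f,f')\le v$ for $f,f'\in\mathcal G_k$;*

(ii) *$\nu(\sigma_Q\notin\mathcal G_k)\le\delta$ for every chain measure $\nu$ of level $k$ and every cell $Q\subset[0,T]$ of level $k-1$ in its body.*

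PROOF. By (14), the statement holds for $\delta=1/(10L)$ and some large $v$. We assume it for a pair $(v,1/(10L))$, with constants $\theta,\epsilon_1$ and sets $\mathcal G_j$, and prove it for $(3v/4,\delta)$ with arbitrary $\delta$. Iteration then gives the lemma.

*Step* 1. By (14) and the Arzelà–Ascoli theorem, there is a fixed compact set $\mathcal K$ of shapes with $\pi_j(\mathcal K^c)\le1/10$ for all $j<k$. Let $\mathcal P_j$ be the set of $f\in\mathcal K$ whose shapes on the $L$ subintervals of length $1/L$ all lie in $\mathcal G_j$. Then $\pi_j(\mathcal P_j)\ge7/10$.

Put $\theta'=\theta/(2L)$. Partition $\mathcal P_j$ into at most $n_0=n_0(\theta')$ Borel *classes* of diameter at most $\theta'$. Since addition is commutative, $f([0,1])+f([0,1])$ is covered by the sums over *unordered* pairs of subintervals. Thus, if $L^\epsilon\le1.1$ and $f,f'$ are in the same class,
$$\operatorname{vol}_{\theta'}(f,f')\le\operatorname{vol}_{2\theta'}(f,f)\le\tfrac12L(L+1)L^{-Hd}v\le0.6\,v. \tag{15}$$

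*Step* 2. Let $m$ be large. Call a cell of level $j+m$ *rich* if, for each union $\mathcal S$ of classes with $\pi_j(\mathcal S)\ge1/3$, at least a fraction $\tau$ of its subcells of level $j$ have shape in $\mathcal S$, and likewise for $-\mathcal S$.

In a rich cell, the classes of frequency less than $\tau/n_0$ have total frequency less than $\tau$, and hence total $\pi_j$-measure less than $1/3$. Since $7/10>2/3$, any two rich cells have a common class of frequency at least $\tau/n_0$ in both.

Let $\mathcal G'_k$ be the set of shapes of a cell of level $k-1$ such that:

- for $j=k-1-m,\ k-1-2m,\dots,k-1-m^2$, all subcells of level $j+m$ are rich;
- all subcells of level $k-1-m^2$ have shapes of norm at most $m^2$.

This set is symmetric. By Lemma 7 and (14),
$$\nu(\sigma_Q\notin\mathcal G'_k)\le2^{n_0}C_*^{m^2}e^{-cL^m}+C_*e^{-c_*m^2}\le\delta$$
for large $m$.

*Step* 3. Let $f,f'\in\mathcal G'_k$. Divide $[0,1]^2$ into squares of side $L^{-m}$. Set aside those on whose two sides the shapes of $f$ and $f'$ lie in the same class. Repeat inside each remaining square, for $m$ rounds in all. Each round removes at least a fraction $(\tau/n_0)^2$ of the remaining area.

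A square of side $L^{-i}$ rescales volumes by $L^{-iHd}$, which is $L^{i\epsilon}$ times its area. With $\theta''=\theta'L^{-m^2}$, (15) gives
$$\operatorname{vol}_{\theta''}(f,f')\le L^{\epsilon m^2}\big(0.6\,v+Cm^{2d}(1-\tau^2/n_0^2)^m\big).$$
Fix $m$ so large that the second summand is at most $0.05\,v$. Then decrease $\epsilon_1$ so that $L^{\epsilon_1m^2}\le1.1$. $\square$

PROPOSITION 10. *For every $\gamma>0$ there is $\epsilon_2>0$ such that $\gamma_k\le\gamma$ whenever $k\le K$ is regular, $\epsilon\le\epsilon_2$ and $gL^{-k/(d+1)}\le\epsilon_2$.*

PROOF. For $k<-1$ we have $\Delta_I=0$, and for $k=-1$ we have $\Delta_I\le g$. Let $k\ge0$ and take $v,\delta,\theta$ as in Lemma 9.

The pairs $(s,t)$ entering $\Delta_I$ are covered by at most $C_L$ products $Q\times Q'$ of cells of level $k-1$ in $M_I\cap[0,T]$, with at least one cell between $Q$ and $Q'$. Use that cell as a gap. If both shapes lie in $\mathcal G_k$, the set of jumps for which $B(Q)$ and $B(Q')$ are at distance less than $\theta\ell_{k-1}^H$ has measure at most $v$. By Lemma 8, outside an event of $\nu$-measure $C_*(\delta+v^{c_*})$, all these pairs satisfy $|B_t-B_s|\ge\theta\ell_{k-1}^H$.

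In the hard case, $\Delta_I$ then vanishes if $\epsilon_2$ is small. In the soft case, since $H(d+1)-2\ge1/(d+1)$,
$$\Delta_I\le\ell_{k+1}^2\,g\,(\theta\ell_{k-1}^H)^{-d-1}\le C_L\theta^{-d-1}gL^{-k/(d+1)}.$$
Choose $v$ and $\delta$, and then $\epsilon_2$. $\square$

**5. Proofs of Theorems 1 and 2.** Choose $H_0$ and $g_0$ so that Proposition 10 applies with $\gamma=\gamma(\eta_0)$ at all regular levels $-1\le k\le K$. By Proposition 4 and induction, every level $k\le K+1$ is regular.

Let $\mathcal W_k$ be the product of all the weights $w_i$ of level $k$. Since $\ell_{K+1}/100\ge T$, the variable $\mathcal W_{K+1}$ is a constant multiple of $W(D_T)$. It is the density of a chain measure $\nu$ whose body contains $[0,T]$, and expansion shows that $\nu$ has mass $1+O(\eta_0)$. Therefore
$$\mathbb Q_T\le2\nu. \tag{16}$$
Next let $j=K-m\ge0$, and suppose that $\mathcal H_k(\eta)$ holds for $j\le k\le K+1$. Expansion and the bound on $z_I$ give
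$$\mathbb E|E_j\mathcal W_j-1|+|\mathbb E\mathcal W_{K+1}-1|\le C(m)\eta,\qquad \mathcal W_{K+1}\le(1+C(m)\eta)\,\mathcal W_j\,W(D^j), \tag{17}$$
where $D^j=\{(s,t)\in D_T:t-s>\ell_j/100\}$.

PROOF OF THEOREM 1. Part (i) follows from (14) and (16), since two times at distance at most $\ell_j$ lie in the same or adjacent cells of level $j$.

For (ii), apply Lemma 8 to the first and last cells of level $K-1$ in $[0,T]$, with one gap between them. The event $|B_T|\le\lambda T^H$ confines the jump to a ball of radius $C_L\lambda$. If $R_T\le\lambda T^H$, the averages of $B$ over the two cells differ by at most $2\sqrt L\lambda T^H$, which again confines the jump to such a ball. $\square$

PROOF OF THEOREM 2. Fix $\eta>0$. Proposition 10 and finitely many applications of Proposition 4 give a $k_1$, independent of $T$, such that $\mathcal H_k(\eta)$ holds for $k_1\le k\le K+1$ when $\epsilon$ is small enough.

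Fix $m$ and let $j=K-m$. For large $T$, (17) gives $\mathbb E|\mathcal W_{K+1}-\mathcal W_j|\le C(m)\eta$, and hence $\mathbb E|E_j\mathcal W_{K+1}-1|\le C(m)\eta$. As $\eta$ is arbitrary, the total variation distance between the laws of $\varphi_j$ under $\mathbb Q_T$ and $\mathbb P$ tends to zero.

By (14), under both measures,
$$T^{-H}\sup_{[0,T]}|\zeta^{0,\ell_j}|\le\lambda\sqrt{m+2}\,L^{-Hm}$$
except with probability $C_*e^{-c_*\lambda^2}$. Letting $m\to\infty$ and then $\lambda\to\infty$ proves weak convergence. The moments converge by Theorem 1(i). $\square$

**6. Proof of Theorem 3.** Now $\epsilon>0$ is fixed. Let $j=K-m$, $N_0=L^m$ and $n=N_0/2-1$. The even cells $Q_0,\dots,Q_n$ of level $j$ in $[0,T]$ are called *pieces*, and the $n$ cells between them will be gaps. Let $\sigma_\alpha$ be the shape on $Q_\alpha$, and let $y_\alpha=\ell_j^{-H}B_{2\alpha\ell_j}$.

Choose $\varrho>0$ with $\inf_{|x|\le\varrho}V(x)>0$, or $\varrho=g$ in the hard case. Let $q$ be the uniform density on the ball of radius $\varrho\ell_j^{-H}/2$, let $p=q*q$, and set
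$$\rho_{\alpha\beta}(z)=\int_0^1\!\!\int_0^1p\big(z+\sigma_\beta(t)-\sigma_\alpha(s)\big)\,ds\,dt. \tag{18}$$
We first show that these densities are uniformly integrable on average.

LEMMA 11. *For all $\delta,\Lambda>0$ there is $\lambda$, independent of $m\ge1$ and $T$, such that*
$$\mathbb Q_T\Big(\sum_{\alpha\ne\beta}\int(\rho_{\alpha\beta}-\lambda)_+>\delta n^2\Big)\le e^{-\Lambda n}.$$

PROOF. Use units in which $\ell_j=1$. A *square of depth* $l\ge1$ is a product of two cells of level $j-l$ lying in different pieces. Two such squares in the same $Q_\alpha\times Q_\beta$ are *partners* if they are disjoint but their parents intersect. Each square has at most $9L^2$ partners, and the products of partners cover $(Q_\alpha\times Q_\beta)^2$ up to a null set. Put
$$e(S,S')=\int_S\int_{S'}(p*p)(B_t-B_s-B_{t'}+B_{s'})\,ds'dt'\,ds\,dt .$$
Call $S$ *bad* if $e(S,S')>\lambda_1L^{-2l-\epsilon l/2}$ for some partner $S'$.

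In one coordinate, two partners are separated by a cell of level $j-l$. If a jump $L^{-lH}z$ is inserted there, then $\int e(S,S')\,dz=L^{-2l-\epsilon l}$. So the threshold is exceeded on a set of $z$ of measure at most $v_l=\lambda_1^{-1}L^{-\epsilon l/2}$.

Let $N_l=N_0L^l$ and $f_l=\delta'/l^2$, with $\delta'$ a small multiple of $\min(\delta,1)$. Suppose that more than $f_lN_l^2$ squares of depth $l$ are bad. Then one of the at most $2N_l$ diagonals of the grid contains $f_lN_l/2$ of them. From these we can greedily select $n'=\lceil c_*f_lN_l\rceil$ whose sides are more than $4L$ cells away from the sides of the other selected squares.

There are at most $2N_l(C_*/f_l)^{n'}$ such selections, including the choice of partners. Each selected energy depends on its own jump only. By Lemma 8 and (16), the probability of having so many bad squares is at most
$$2N_l\big(C_*f_l^{-C_*}v_l^{c_*}\big)^{n'}.$$
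For large $\lambda_1$ the bracket is at most $\lambda_1^{-c_*/2}$ for all $l$, and the sum over $l$ is at most $e^{-\Lambda n}$.

Outside these events, write $\rho_{\alpha\beta}=\rho'+\rho''$, where $\rho''$ is the contribution of the points that lie in a bad square. The masses of the $\rho''$ sum to at most $N_0^2\sum f_l\le\delta n^2/2$. Summing over partners gives $\int(\rho')^2\le9L^2\lambda_1\sum_lL^{-\epsilon l/2}$. Since $(\rho_{\alpha\beta}-\lambda)_+\le\rho''+(\rho')^2/\lambda$, any large $\lambda$ will do. $\square$

PROOF OF THEOREM 3. *Step* 1. Fix $\Lambda>0$. Let $F$ be the event that:

(a) $|y_\alpha|\le1$ for all $\alpha$;

(b) $\sum_\alpha\|\sigma_\alpha\|_\infty\le Rn/4$;

(c) $\sum_{\alpha\ne\beta}\int(\rho_{\alpha\beta}-\lambda)_+\le\delta n^2/4$;

(d) $\rho_{\alpha\beta}(y_\beta-y_\alpha)\le1/n$ for all $\alpha\ne\beta$.

By Lemma 6, choose $R$ so that (b) fails with probability at most $e^{-\Lambda n}$. Given a small $v$, take $\delta=\delta(R,v)$ from Lemma 13. By Lemma 11, choose $\lambda$ so that (c) fails with probability at most $e^{-\Lambda n}$.

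If (d) fails and $T$ is large, then $W(D^j)\le\exp(-c'\ell_j^\epsilon/n)$, with $c'>0$ depending on $V$; in the hard case $W(D^j)=0$. By (17), the probability of this tends to zero as $T\to\infty$ with $m$ fixed.

We apply Lemma 8 to $F$. Jumps do not change shapes, and the map from the jumps $(z_\alpha)_{\alpha\in A}$ to $(y_\alpha)_{\alpha\in A}$ is triangular and preserves measure. If $|A|\ge9n/10$, then by (b) at least $n/2$ indices in $A$ have $\|\sigma_\alpha\|_\infty\le R$. Apply Lemma 13 to these indices and (a) to the others. For large $m$, the sections of $F$ have measure at most $(C\sqrt v)^n$. Hence $\mathbb Q_T(F)\le e^{-\Lambda n}$ if $v$ was chosen small enough.

Since $\Lambda$ is arbitrary, the portmanteau theorem gives
$$\lim_{m\to\infty}N_0^{-1}\log\mu\Big(\max_{i\le N_0}|X_{i/N_0}|<N_0^{-H}\Big)=-\infty. \tag{19}$$
This implies the small ball assertion.

*Step* 2. Suppose that $\mu$ is Gaussian. It is centered by symmetry. By Lemma 6, the means of the norms of the $L^l$ increments of $X$ over the grid of mesh $L^{-l}$ have average at most $C_*L^{-lH}$.

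The event in (19) occurs if, for every $l\le m$, all coordinates of these increments are smaller in absolute value than $c_*2^{l-m}N_0^{-H}$. For a centered Gaussian vector, the inequality of Šidák (1967) states that $P(|\xi_i|<t_i\text{ for all }i)\ge\prod P(|\xi_i|<t_i)$. Also $P(|\xi_i|<t)\ge c/(1+E|\xi_i|/t)$. By Jensen's inequality, the probability in (19) is therefore at least
$$\exp\Big(-C_*\sum_{l=0}^mL^l(m-l+1)\Big)\ge e^{-C_*N_0}.$$
This contradicts (19). $\square$

**7. Technical lemmas.**

LEMMA 12. *There are $A_0\geq 1$ and $\kappa_0>0$, depending only on $d$, such that the following hold.*

(i) *If $\Lambda$ is a power of two or $\infty$, $\mathcal A\subset\mathbb Z$ is finite and $0\le s\le\kappa_0$, then $\mathbb E\exp\big(s\sum_{i\in\mathcal A}[\zeta^{1,\Lambda}]_{1,i}^2\big)\le e^{Cs|\mathcal A|}$.*

(ii) *Let $10A_0\le\Lambda<\infty$, $\zeta=\zeta^{1,\Lambda}$ and $[h]_{\Lambda,x}<\infty$. Let $f$ be a bounded function of the increments on an interval of length $l$ in $[x-9\Lambda,x+9\Lambda]$. There are $0\le u\le C(l)\Lambda^{H-1}[h]_{\Lambda,x}$ and a standard normal $\xi$, linear in the noise, with*
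$$\mathbb Ef(\zeta+h)=\mathbb E\big[f(\zeta)e^{u\xi-u^2/2}\big].$$
*If $f$ is even, then $|\mathbb Ef(\zeta+h)-\mathbb Ef(\zeta)|\le u^2e^{u^2}\|f(\zeta)\|_2$.*

(iii) *If $f_i\in[0,1]$ is a function of the increments of $\zeta^{1,\infty}$ on $[3i-10,3i+11]$ and $\mathbb Ef_i\le9/10$, then $\mathbb E[f_1\cdots f_n]\le Ce^{-cn}$.*

(iv) *There is a smooth $h$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, whose Cameron–Martin norm for the increments of a coordinate of $\zeta^{1,\infty}$ is at most $C$.*

PROOF. The spectral density of $\zeta^{1,\Lambda}$ is a constant times $\int_1^\Lambda y^{2H}|\mathcal F\psi(yp)|^2dy$. For $\Lambda\ge2$ it is at least $ce^{-3\sqrt{|p|}}$, and for $\Lambda=2$ it is at most $Ce^{-2\sqrt{|p|}}$.

(i) The $m$th derivative of $\zeta^{1,2}$ has variance at most $C^m(m!)^4$. By the Sobolev inequality, $[\zeta^{1,2}]_{1,0}$ has bounded mean when $A_0$ is large. As a Gaussian seminorm, it then has Gaussian tails.

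The variables $Y_{q,l}=[\zeta^{2^q,2^{q+1}}]_{2^q,2^ql}$ have this same law. They are independent for different $q$ and finitely dependent in $l$. By (2), $1-H\ge3/5$ and the Cauchy–Schwarz inequality,
$$\sum_{i\in\mathcal A}[\zeta^{1,\Lambda}]_{1,i}^2\le C\sum_{q\ge0}2^{-11q/10}\sum_{i\in\mathcal A}Y^2_{q,\lfloor i/2^q\rfloor}\le C\sum_{q\ge0}2^{-q/10}\sum_{l\in\mathcal A_q}Y_{q,l}^2,$$
where $|\mathcal A_q|\le|\mathcal A|$. Hölder's inequality over residue classes of $l$ gives (i).

(ii) Put $S=\Lambda^{H-1}[h]_{\Lambda,x}$. Within distance one of the interval, $|h^{(m)}|\le CS10^{-m}(m!)^2$ for $m\ge1$. Subtract a constant from $h$, and multiply by a Gevrey cutoff of class $3/2$ that equals one on the interval and vanishes at distance one from it. By Leibniz's rule, the result $\tilde h$ satisfies $\|\tilde h^{(m)}\|_{L^2}\le C(l)S(m+1)10^{-m}(m!)^2$ for $m\geq 0$. Since $e^{3\sqrt{|p|}}\le C\sum_m81^mp^{2m}/(4m)!$ and $(m!)^4\le(4m)!$,
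$$\int|\mathcal F\tilde h(p)|^2e^{3\sqrt{|p|}}\,dp\le C(l)S^2.$$
The Cameron–Martin formula now gives the identity. For even $f$, the exponential may be replaced by $e^{-u^2/2}\cosh(u\xi)$. This has mean one and variance $\cosh(u^2)-1\le u^4e^{u^2}$.

(iii) Fix a large power of two $\Lambda$ and keep only the indices divisible by $\Lambda$. These $f_i$ are independent given $\zeta^{\Lambda,\infty}$. Put $S_i=[\zeta^{\Lambda,\infty}]_{\Lambda,3i}$. By (ii), the conditional mean of $f_i$ differs from $\mathbb Ef_i(\zeta^{1,\Lambda})$ by at most $C\Lambda^{H-1}S_i$. It is therefore at most
$$0.9+C\Lambda^{H-1}(1+S_i)\le0.95\exp(C\Lambda^{H-1}S_i^2).$$
Multiply these bounds and apply (i) after rescaling.

(iv) Take for $h'$ a Gevrey bump of class $3/2$ with integral one. The derivative of $\zeta^{1,\infty}$ has spectral density at least $c|p|^{1-2H}$ for $|p|\le1$ and at least $ce^{-3\sqrt{|p|}}$ elsewhere. The quotient of $|\mathcal Fh'|^2$ by this density is integrable. $\square$

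The last proof uses the conditioning argument of Montanari (2008) and Raghavendra and Tan (2012).

LEMMA 13. *For all $R,v>0$ there is $\delta>0$ such that, for every $\lambda>0$ and all $n\ge n_0(R,v,\lambda)$, the following holds. Let $q$ be a bounded even probability density supported in the unit ball $\mathbb B$. Let $\sigma_1,\dots,\sigma_n$ be shapes of norm at most $R$, and define $\rho_{\alpha\beta}$ by* (18) *with $p=q*q$. If $\sum_{\alpha\ne\beta}\int(\rho_{\alpha\beta}-\lambda)_+\le\delta n^2$, then*
$$E=\{y\in\mathbb B^n:\ \rho_{\alpha\beta}(y_\beta-y_\alpha)\le1/n\text{ for all }\alpha\ne\beta\}$$
*has Lebesgue measure at most $v^n$.*

PROOF. Suppose not, and let $y$ be uniform on $E$. Its entropy relative to the uniform law on $\mathbb B^n$ is at most $\Lambda n$, where $\Lambda=\Lambda(v)$.

Reveal the coordinates in uniformly random order. Let $D_r$ be the mean conditional relative entropy of the next coordinate after $r$ have been revealed. By the chain rule, $\sum_{r<n}D_r\le\Lambda n$. Also $D_{r+1}-D_r\ge0$ is the mean conditional mutual information of the next two coordinates. So some $r\le n/2$ has $D_r\le2\Lambda$ and $D_{r+1}-D_r\le6\Lambda/n$. By Markov's inequality, we can fix $r$ indices and their values so that the two corresponding averages over the remaining indices are at most $6\Lambda$ and $18\Lambda/n$.

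Let $\phi_\alpha$ be the conditional density of a remaining coordinate $y_\alpha$, truncated at height $M$. By the entropy bound, for some $M=M(\Lambda)$ the $\phi_\alpha$ have average mass at least $1/2$. Let $m_\alpha$ be the occupation measure of $\sigma_\alpha$, and let $f$ be the average of $\phi_\alpha*m_\alpha*q$ over the remaining indices. It has mass at least $1/2$ and is supported in the ball of radius $R+2$. Hence
$$0<c(R)\le\int f^2=\operatorname*{avg}_{\alpha,\beta}\iint\rho_{\alpha\beta}(y'-y)\phi_\alpha(y)\phi_\beta(y')\,dy\,dy'.$$
The diagonal terms contribute at most $2M/n$, and the parts $(\rho_{\alpha\beta}-\lambda)_+$ at most $4M\delta$. By Pinsker's inequality and the definition of $E$, the parts $\min(\rho_{\alpha\beta},\lambda)$ contribute at most $1/n+C\lambda\sqrt{\Lambda/n}$. With $\delta=c(R)/(8M)$, this is impossible for large $n$. $\square$
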